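# Strong resolution of singularities with monomial fibre products

Claude

*Autonomous unpublished manuscript*

A resolution $X'\to X$ presents a singular scheme as a regular one with some points identified. The identifications are recorded by the fibre product $X'\times_XX'$. Its ideal is generated by the differences $x_i(p)-x_i(q)$ of the coordinates of $X$, so over $\mathbb C$ it measures the distance between the images of two points $p,q$ of $X'$.

The resolution theorems make $X'$ and the exceptional divisor simple, but they give no normal form for this ideal. Nor can it just be resolved afterwards, because it lives on $X'\times X'$ and we may only blow up $X'$. We show that a different choice of centers makes the fibre product monomial as well, in every dimension and in a canonical way.

Keywords: Resolution of singularities, Lipschitz geometry, polar varieties.

AMS Classification: 14E15, 14B05, 32S45.

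## The result

Schemes are separated and of finite type over a field $K$ of characteristic zero. On a regular scheme with a simple normal crossings boundary, a blowup is *combinatorial* if its center is locally an intersection of boundary components. A *monomial* is a unit times a product of local equations of such components.

Let $X$ be a reduced, nowhere dense, closed subscheme of a regular equidimensional scheme $W$. Fix an integer $N\ge\dim W$. **We construct a proper birational morphism $\varepsilon:W'\to W$, which is an isomorphism outside $\operatorname{Sing}X$, with the following five properties.**

> *Explicitness.* $\varepsilon$ is a sequence of blowups whose centers are regular and have normal crossings with the exceptional divisors.
>
> *Embeddedness.* The strict transform $X'$ is regular and transversal to the exceptional divisor $E$.
>
> *Excision.* $X'\to X$ depends only on $X$ and $N$.
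>
> *Equivariance.* $\varepsilon$ commutes with field extensions and with closed embeddings $W\to W^+$, $\dim W^+\le N$. It commutes with smooth morphisms $W^-\to W$ of relative dimension $r$, taking $N+r$ for $W^-$.
>
> *Monomiality.* Give $X'\times X'$ the boundary induced by $E$. There is a sequence $T\to X'\times X'$ of combinatorial blowups such that, at each geometric point of $T$, the ideal of $X'\times_XX'$ pulls back to
> $$(\nu_1z_1,\ \ldots,\ \nu_rz_r,\ \nu),\qquad \nu_1\mid\nu_2\mid\cdots\mid\nu_r\mid\nu. \tag{$*$}$$
> The $\nu_i$ are monomials, $\nu$ is a monomial or zero, and the $z_i$ together with the boundary equations are part of a regular system of parameters.

The choice $N=\dim W$ gives a resolution which commutes with all smooth morphisms, hence with group actions. We also obtain the following.

(I) For every $m$, combinatorial blowups of $(X')^m$ transform $X'\times_X\cdots\times_XX'$ into a subscheme defined locally by products of regular parameters.

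(II) The logarithmic Fitting ideals of $X'\to X$, generated by the minors of a given size of its logarithmic Jacobian matrix, are principal and monomial. By [BBGM, Thm. 1.2] this is equivalent to the existence of *Hsiang–Pati coordinates* $(u,v)$ at all points of $X'$. In these étale coordinates the pull-back of $\Omega_X^1$ is generated by forms $d(u^{\alpha_i})$ and $d(u^{\beta_j}v_j)$, with the $\alpha_i$ linearly independent and all exponents totally ordered.

(III) Every nowhere zero ideal $I$ on $W$ has a principalization $W'\to W$ with centers over $V(I)$ which is explicit, commutes with smooth morphisms, and satisfies *monomiality* for $W'\times_WW'$.

Over $\mathbb C$, formula $(*)$ says that the ambient distance between two points of $X$ is locally on $T$ comparable to $\sum|\nu_iz_i|+|\nu|$. The last section carries the construction over to complex analytic spaces.

Resolutions with the first two properties go back to Hironaka [H], and canonical ones to Villamayor [V], Bierstone–Milman [BM] and Encinas–Villamayor [EV]. The first four properties, without the integer $N$, define the strong resolutions of Encinas–Hauser [EH]. Later work shortened the proofs [W1, K2], introduced weighted centers [ATW2, Mc] and treated quasi-excellent schemes [Tm, W3]. I know of no earlier result of the type $(*)$ in arbitrary dimension.

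Statement (II) is the first order part of *monomiality* along the diagonal. It was proved for isolated surface singularities by Hsiang–Pati [HP] and Pardon–Stern [PS], and conjectured in general by Youssin, see [BBGM, Conj. 1.1]. Belotto da Silva, Bierstone, Grandjean and Milman [BBGM] proved it in dimension at most three. Jiang [J] treats the first two Fitting ideals locally in any dimension.

There are two limitations. I have not been able to make the construction independent of $N$, so *excision* compares embeddings of bounded dimension, with an arbitrary bound. And, as in [EH], the centers need not lie in the strict transforms of $X$.

## Idea of proof

Think of an arc on a blowup $W'$ of $W$ as lying in a box, whose side lengths are the elementary divisors of the logarithmic Jacobian matrix. We carry along a monomial $\rho$, the *scale*, which is divisible by all of them. If a center is cut out in directions whose side length is $\rho$, its blowup only shortens these sides. Such *short* blowups, together with combinatorial ones, preserve $(*)$. The task is to resolve $X$ with these two kinds alone.

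We therefore never differentiate a transform of an ideal. We differentiate on $W$ and multiply derivatives of order $j$ by $\rho^j$. This defines an order at the scale $\rho$, and an ideal $J$ whose principalization lowers that order. We need $J$ to be generated by monomials and by the equations of a regular subscheme $Z$ cut out in short directions.

Since the derivatives come from $W$, the subscheme $Z$ is the transform of a polar variety which is known before the first blowup. So are the loci in $Z$ where the other generators vanish. They have larger codimension and can be removed first. This gives ideals $\mathfrak a_1,\dots,\mathfrak a_N$ on $W$, which are constructed in this order and treated in the opposite order. They are built from Chow equations, which forces enough short directions to exist.

Superscripts refer to the appendix, where the sources of the ideas are listed.

# CONSTRUCTIONS

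## Concepts

All constructions are defined over $K$ and commute with field extensions, and all assertions can be checked over its algebraic closure. In the proofs we take $K$ algebraically closed and points closed. Until *"Resolution of schemes"* we have $N=\dim W$. We write $X_c$ for the union of the components of $X$ of codimension $c$.

Boundaries are ordered simple normal crossings divisors, with local equations $u_1,\dots,u_s$. An ideal is *monomial* if it is locally generated by monomials; the zero ideal is allowed. Ideals and their total transforms are denoted by the same letter. For an ideal $\mathfrak b$ on $W$, let $D^j\mathfrak b$ be generated by the derivatives of order $\le j$ of its elements. It is always computed on $W$ and then pulled back.

We use canonical resolution with control $1$, see [K2, Thm. 3.69], [W1] or [EH].

> **(R)** To a nowhere zero ideal $J$ on a regular scheme with boundary is associated a sequence of blowups in regular centers having normal crossings with the boundary. At each blowup the exceptional divisor is added to the boundary, and its ideal is divided out of $J$ once. Each center lies in the zero set of the current transform of $J$, and the last transform is $1$. The sequence commutes with smooth morphisms and field extensions, empty blowups and empty divisors being ignored.

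We shall apply (R) only to ideals generated locally by products of regular parameters.

A *scaled model* $(W',E,\rho)$ consists of a sequence of such blowups $\sigma:W'\to W$, its exceptional divisor $E$, and an invertible monomial ideal $\rho$, subject to the following condition. Locally there are a basis $\theta_1,\dots,\theta_N$ of $\sigma^*T_W$ and monomials $\lambda_1\mid\cdots\mid\lambda_N\mid\rho$ such that
$$\lambda_1\theta_1,\ \dots,\ \lambda_N\theta_N\quad\text{is a basis of }T_{W'}(-\log E). \tag{1}$$
Both sheaves are regarded as sheaves of rational vector fields. The process starts with the scaled model $(W,\emptyset,1)$.

The sections of $\rho\cdot\sigma^*T_W$ are the *short fields*. They are logarithmic. Functions $h_1,\dots,h_c$, $c\ge1$, vanishing at a point $a$ form a *short system* if the matrix $(\rho\theta_ih_j)(a)$ has rank $c$. Logarithmic fields are tangent to the stratum of $E$ through $a$, so $(u,h)$ is then part of a regular system of parameters.

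A blowup is *short* if its center is locally defined by a short system and some of the $u_i$, possibly none. Under a short blowup with exceptional ideal $e$ we replace $\rho$ by $\rho e$. Under a combinatorial blowup we pull $\rho$ back.

The *Taylor ideals*$^{\langle1\rangle}$ of $\mathfrak b$ on a scaled model are
$$G_d(\mathfrak b)=\sum_{j\le d}\rho^jD^j\mathfrak b,\qquad G(\mathfrak b)=\sum_{j\ge0}\rho^jD^j\mathfrak b .$$
If $D^B\mathfrak b=1$, then $G(\mathfrak b)=G_B(\mathfrak b)$ on every scaled model.

## Chow ideals

Let $U\subset\mathbb A^m$ be closed and regular, and let $Y\subset U$ be reduced of pure dimension $n$ and of codimension $c\ge1$. Let $R$ be the Chow form of the projective closure of $Y$. For a linear map $\pi=(\pi_0,\dots,\pi_n):\mathbb A^m\to\mathbb A^{n+1}$ set
$$P_\pi(x)=R\big(\pi_0-\pi_0(x),\dots,\pi_n-\pi_n(x)\big).$$
This is a polynomial in $x$ and $\pi$. For general $\pi$ it is the pull-back of an equation of the divisor $\pi_*[Y]$.

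The *Chow ideal*$^{\langle2\rangle}$ $\operatorname{Ch}(Y)$ is the integral closure of the ideal of $\mathcal O_U$ generated by all $P_\pi$. We put $\operatorname{Ch}(\emptyset)=1$. It will be shown to be independent of the embedding of $U$.

Let $A$ be an affine space and $\mathfrak c$ an ideal on $W\times A$. Its *content* is the smallest ideal $\mathfrak a$ on $W$ with $\mathfrak c\subset\mathfrak a\mathcal O_{W\times A}$. It is generated by the restrictions of $\mathfrak c$ to the slices $W\times\{t\}$.

For any $\mathfrak a$, the locus where $\mathfrak c\not\subset\mathfrak a\mathcal O$ is a union of associated subvarieties of $\mathcal O/\mathfrak a\mathcal O$, hence a union of fibres $\{y\}\times A$. So the content at $y$ is determined by the stalk of $\mathfrak c$ at any one point above $y$.

## Polar ideals

Let $\mathfrak a_1$ be the ideal of $X_1$. Suppose that nowhere zero ideals $\mathfrak a_1,\dots,\mathfrak a_c$ have been defined. Work on an affine open subset of $W$, choose $B$ with $D^B\mathfrak a_l=1$ for $l\le c$, and choose generators of all $D^j\mathfrak a_l$.

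By a *generic element* of one of these ideals we mean a linear combination of its generators with new variables as coefficients. For $0\le j,m\le B$ and $l\le c$ take independent generic elements
$$g_{j,1},\dots,g_{j,c}\ \text{ of }D^j\mathfrak a_c,\qquad b_{m,l}\ \text{ of }D^m\mathfrak a_l .$$
Let $A$ be the affine space of all coefficients. Let $Y_{c+1}\subset W\times A$ be the reduced union of $X_{c+1}\times A$ and of all irreducible components of codimension exactly $c+1$ of the schemes
$$V(g_{j,1},\dots,g_{j,c},b_{m,l}).$$
The next *polar ideal*$^{\langle3\rangle}$ is
$$\mathfrak a_{c+1}=\text{the content of }\operatorname{Ch}(Y_{c+1}).$$
Since $Y_{N+1}$ contains no fibre $\{y\}\times A$, we have $\mathfrak a_{N+1}=1$.

## The blowups

Choose $B\geq 1$ with $D^B\mathfrak a_c=1$ for all $c$. For $c=N,\dots,1$, and for each $c$ for $d=B,\dots,1$, perform the following *round* $(c,d)$.

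**(A)** Write $G(\mathfrak a_c)$ as the product of an invertible ideal and an ideal whose zero set has codimension $\ge2$. Apply (R) to the second factor and pull back $\rho$. Afterwards $\mu=G(\mathfrak a_c)$ is invertible.

**(B)** Set
$$J=\mu^{-1}G_{d-1}(\mathfrak a_c).$$
If $d>1$, put $J^*=J$. If $d=1$, the strict transform $X_c'$ will be open and closed in $V(J)$. In this case put $J^*=J+\mathfrak a_1\cdots\mathfrak a_{c-1}$ near $X_c'$ and $J^*=J$ elsewhere, the empty product being $1$. Apply (R) to $J^*$ and replace $\rho$ by $\rho J^*$.

The morphism $\varepsilon$ is the composition of all these blowups. For (III), take $X=\emptyset$ and start with $\mathfrak a_1=I$.

## Comments

The passage from $J$ to $J^*$ prevents $X_c'$ itself from being blown up. It also separates $X_c'$ from all later centers.

For the cusp $(t^2,t^3)$, put $t_1=t$ and $t_2=ts$ on the blowup of $X'\times X'$. The ideal $(*)$ is $(t^2(s-1))$ at $s=1$ and $(t^2(s+1),t^3)$ at $s=-1$. The Puiseux exponent $3/2$ is thus seen away from the diagonal.

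*Monomiality* does not follow from (II). Let $X\subset\mathbb A^4$ be the union of the surfaces $z=w=0$ and $z=x^2$, $w=y^3$. Blowing up the origin in each of them gives a resolution with Hsiang–Pati coordinates. On the product of the two components, one combinatorial blowup yields the ideal $\mathfrak d=(uz_1,uz_2,u^2v^2,u^3)$ at a point where the boundary is $u=0$. The ideal $(\mathfrak d:u^2)+(u)$ is not reduced, whereas it is reduced for any ideal of the form $(*)$. Further combinatorial blowups change nothing at this point.

*Monomiality* fails in characteristic $p$, already for curves. For $(t^p,t^{p+1})$ and $t_2=t(1+z)$ the ideal is $t^pz\cdot(z^{p-1},t)$. Along the diagonal of a curve, $(*)$ would be principal.

# PROOFS

## Logical structure

The first two sections show that the polar ideals are intrinsic. *"Short blowups"* shows that (1) persists. *"Rank"* supplies short systems inside $J$, and *"Centers"* shows that the rest of $J$ is monomial. *"Taylor expansion"* shows that the Taylor ideals remain monomial. These facts are combined in *"Decrease of order"*, which proves that $X$ is resolved by short and combinatorial blowups. *"The diagonal"* deduces $(*)$ for any such sequence.

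## Invariance of Chow ideals

*The ideal $\operatorname{Ch}(Y)$ has zero set $Y$, and equals the ideal of $Y$ at its regular points. It is independent of the embedding of $U$ and commutes with smooth morphisms and field extensions.*

For $y\in U$ and general $\pi$, the map $\pi$ is finite on $Y$, and its fibre through $y$ contains no point of $Y$ other than $y$. This gives the zero set. The Chow form commutes with field extensions. Integral closure commutes with these and with smooth morphisms, and it is detected by arcs $\gamma:\operatorname{Spec}K[[t]]\to U$, see [HS].

Let $\gamma$ have origin $y\in Y$ and not lie in $Y$. Put $M=\widehat{\mathcal O}_{Y,y}$. The ideal $\mathfrak q=(x_i-\gamma_i(t))_i$ of the graph of $\gamma$ has finite colength in the $(n+1)$-dimensional ring $M[[t]]$. We claim that
$$\operatorname{ord}_\gamma\operatorname{Ch}(Y)=e(\mathfrak q;M[[t]]), \tag{2}$$
the Samuel multiplicity.

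Take $\pi$ general and write $P_\pi=p\circ\pi$. The left side is $\operatorname{ord}_tp(\pi\gamma)$. Let $S$ be the completed local ring of $\mathbb A^{n+1}$ at $\pi(y)$. The finite $S$-modules $M$ and $S/(p)$ have the same length at each prime of height one. By the associativity formula, $M[[t]]$ and $(S/(p))[[t]]$ have the same multiplicity with respect to the $n+1$ elements $\pi_i-\pi_i\gamma(t)$.

The second module is Cohen–Macaulay, so its multiplicity is the colength $\operatorname{ord}_tp(\pi\gamma)$. In $M[[t]]$ these elements are general linear combinations of generators of $\mathfrak q$. By the theorem of Northcott–Rees they generate a reduction of $\mathfrak q$. This proves (2).

The right side of (2) does not involve the embedding. For a smooth morphism and an arc above $\gamma$, the ring becomes $M[[t,w]]$ and the ideal becomes $\mathfrak q+(w-w(t))$, which has the same multiplicity. If $Y$ is regular at $y$, then $\mathfrak q$ is generated by $n$ regular parameters and $t^o$, where $o$ is the order of the ideal of $Y$ along $\gamma$. Its multiplicity is $o$. The assertions follow.

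## Invariance of polar ideals

*The $\mathfrak a_c$ are independent of the choices, hence globally defined, and commute with smooth morphisms and field extensions. Outside $\operatorname{Sing}X$, the ideal $\mathfrak a_c$ is the ideal of $X_c$. In the situation of (III), all $\mathfrak a_c$ are $1$ outside $V(I)$.*

Adding a redundant generator replaces $Y_{c+1}$ by its inverse image under a smooth surjection $W\times A'\to W\times A$ over $W$. The Chow ideal is pulled back, and its content is unchanged by faithful flatness.

Increasing $B$ adds variables, and adds schemes on which a generic element of the unit ideal vanishes. These schemes miss a general point of each fibre $\{y\}\times A$, so they do not affect the content. For smooth morphisms and field extensions, use the pulled back generators.

If $\mathfrak a_c=1$ at $y$, then $Y_{c+1}$ coincides with $X_{c+1}\times A$ near a general point above $y$. Next suppose that $y\in X_c\setminus\operatorname{Sing}X$, that $\mathfrak a_l=1$ at $y$ for $l<c$, and that $\mathfrak a_c$ is the ideal of $X_c$ at $y$. Near a general point above $y$, each scheme $V(g_{j,1},\dots,g_{j,c},b_{m,l})$ is then empty or equal to $X_c\times A$. The latter has codimension $c$, so $\mathfrak a_{c+1}=1$ at $y$. The remaining assertions follow by induction on $c$.

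## Short blowups

*(a) If $h$ is a short system of length $c$, the basis in (1) can be chosen such that $\theta_ih=0$ for $i\le N-c$, such that $\lambda_i=\rho$ for $i>N-c$, and such that the short fields $\xi_j=\rho\theta_{N-c+j}$ satisfy $\xi_jh_l=\delta_{jl}$.*

The function $\rho\theta_ih_j=(\rho/\lambda_i)\cdot\lambda_i\theta_ih_j$ vanishes at the given point unless $\lambda_i$ generates $\rho$. A change of basis among the $\theta_i$ with $\lambda_i=\rho$ therefore gives $\xi_jh_l=\delta_{jl}$. For $i\le N-c$ replace $\theta_i$ by
$$\theta_i-\sum_j(\rho\theta_ih_j)\,\theta_{N-c+j}.$$
This field kills $h$. The field $\lambda_i\theta_i$ changes by $-\sum_j(\lambda_i\theta_ih_j)\,\xi_j$, so (1) is preserved.

*(b) Combinatorial and short blowups transform scaled models into scaled models. After a short blowup, $h/e$ is a short system along the strict transform of $V(h)$.*

Under a combinatorial blowup the logarithmic tangent bundle is pulled back. For a short blowup, complete $(u,h)$ to a regular system of parameters $(u,h,w)$. In each of the charts $e=h_j$ and $e=u_i$, the forms $du_i/u_i$, $dw_l$, $dh_j/e$ are a basis of the logarithmic $1$-forms.

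Dually, the new logarithmic fields are those combinations $\zeta$ of the old ones for which all $\zeta h_j$ lie in $(e)$. By (a) they have the basis
$$\lambda_1\theta_1,\ \dots,\ \lambda_{N-c}\theta_{N-c},\ e\xi_1,\ \dots,\ e\xi_c. \tag{3}$$
This is (1) for the scale $\rho e$. Since $e\xi_j$ is logarithmic, $e\xi_j(h_l/e)\equiv\delta_{jl}$ modulo $h_l/e$.

*(c) For a monomial ideal, (R) consists of combinatorial blowups. Suppose instead that, at each of its zeros, $J$ is generated by monomials and a short system $h$. Then (R) consists of short blowups, and the final scale is $\rho J$. The ideal $(h)$ becomes the product of $J$ with the ideal of the strict transform of $Z=V(h)$.*

Treat the first case as that of empty $h$. Locally, $J$ and the boundary are pulled back by the smooth map $(u,h)$ from torus invariant data on $\mathbb A^s\times\mathbb A^c$. By functoriality we may work there, and all centers are torus invariant.

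Suppose that the centers so far were contained in the strict transforms of $Z$. Let $e$ be the product of the exceptional ideals. The current transform $J/e$ contains $(h/e)$, the ideal of the current strict transform of $Z$. So the next center lies in this strict transform too.

The strict transform is a smooth toric variety, whose toric boundary is cut out transversally by the boundary of the ambient scheme. A regular invariant subscheme of it is therefore locally defined by $h/e$ and some boundary equations. Now (b) and induction apply. At the end $J=(e)$.

## Rank

*Let $a$ be a point of a scaled model, $y=\sigma(a)$ and $d\ge1$. Suppose that at $a$*
$$G(\mathfrak a_c)=G_d(\mathfrak a_c)=(\mu)\ne G_{d-1}(\mathfrak a_c).$$
*For $g\in D^{d-1}\mathfrak a_c$ let $\ell(g)$ be the linear form on $T_yW$ with components $(\rho^d\partial_ig/\mu)(a)$, the $\partial_i$ being coordinate fields at $y$. Then the forms $\ell(g)$ span a space of dimension at least $c$.*

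The hypothesis gives $\rho^dD^d\mathfrak a_c=(\mu)$. So some $\ell(g)$ is nonzero, which settles $c=1$.

For $c>1$ put $U=W\times A$ and $\mathfrak c=\operatorname{Ch}(Y_c)$, and fix $t\in A$. Using derivatives in all coordinates of $U$, define a ring homomorphism
$$\tau:\mathcal O_{U,(y,t)}\to\mathcal O_{W'\times A,(a,t)}[[v]],\qquad \tau(f)=\sum_\alpha\rho^{|\alpha|}\,\partial^\alpha f\,\frac{v^\alpha}{\alpha!}.$$
For $f\in\mathfrak c$ we have $\partial^\alpha f\in D^{|\alpha|}\mathfrak a_c\cdot\mathcal O_U$. Hence $\tau(f)$ is divisible by $\mu$. Evaluating the coefficients of $\tau(f)/\mu$ at $(a,t)$ gives a series $\bar f\in K[[v]]$ of order $\ge d$.

The restrictions of $\mathfrak c$ to the slices generate $\mathfrak a_c$. So we can choose $t$ and $f$ such that $\bar f$ has order exactly $d$. Apply $\tau$ to an equation of integral dependence of $f$ over the ideal of the $P_\pi$, divide by the appropriate power of $\mu$ and evaluate. This shows that $\bar f$ is integral over the ideal of the $\bar P_\pi$. Hence $\bar P_\pi$ has order exactly $d$ for some $\pi$, and then for general $\pi$. Let $F_\pi$ be its initial form, a polynomial on $T_{(y,t)}U$.

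Let $\Lambda\subset T_yW$ be the common kernel of the $\ell(g)$. For $|\alpha|=d-1$ write $\partial^\alpha P_\pi=\sum\varphi_ig_i$ with $g_i\in D^{d-1}\mathfrak a_c$. The functions $\rho^dg_i/\mu$ vanish at $a$. By the Leibniz rule, the derivative of $F_\pi$ along any vector of $\Lambda\oplus T_tA$ is therefore zero.

Suppose that $\Lambda$ has codimension at most $c-1$. Then $\dim(\Lambda\oplus T_tA)\ge\dim Y_c+1$, so a general $\pi$ maps $\Lambda\oplus T_tA$ onto its target. Thus $\pi|_U$ is smooth at $(y,t)$, and the kernel $L$ of its differential satisfies
$$L+(\Lambda\oplus T_tA)=T_{(y,t)}U.$$

Each vector of $L$ extends to a field $\sum\zeta_i\partial_i$ tangent to the fibres of $\pi|_U$. This field kills $P_\pi$, whence $\sum\tau(\zeta_i)\,\partial\tau(P_\pi)/\partial v_i=0$. Divide by $\mu$, evaluate, and take the terms of degree $d-1$. It follows that the derivatives of $F_\pi$ along $L$ vanish as well.

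So all derivatives of $F_\pi$ vanish. In characteristic zero this is impossible for a nonzero form of degree $d\ge1$.

## Centers

*In the situation of "Rank", assume that $d\le B$, that $\mu$ is a monomial, and that $\mathfrak a_{c+1}$ is generated at $a$ by a monomial. Then $J=\mu^{-1}G_{d-1}(\mathfrak a_c)$ contains a short system $h$ of length $c$ such that, on $Z=V(h)$, each ideal $D^m\mathfrak a_l$ with $l\le c$ is zero or generated by a monomial at $a$. In particular, $J$ is generated by $h$ and monomials.*

For $g\in D^{d-1}\mathfrak a_c$ the function $h=\rho^{d-1}g/\mu$ lies in $J$ and vanishes at $a$. The field $\rho\partial_i$ is logarithmic, and $\rho$ and $\mu$ are monomials. So $(\rho\partial_ih)(a)$ is the $i$-th component of $\ell(g)$. Also $\ell(\varphi g)=\varphi(y)\ell(g)$, so any generators of $D^{d-1}\mathfrak a_c$ give a spanning set of these forms. By *"Rank"*, for general $t\in A$ the functions
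$$h_i=\rho^{d-1}g_{d-1,i}(\,\cdot\,,t)/\mu,\qquad i=1,\dots,c,$$
form a short system. Thus $Z$ is regular and transversal to $E$. After shrinking it is irreducible.

Divide the pull-back of $\operatorname{Ch}(Y_{c+1})$ to $W'\times A$ by the monomial generating $\mathfrak a_{c+1}$. The quotient has content $1$ at $a$, so it is the unit ideal at $(a,t)$ for general $t$. Near such a point, the inverse image of $Y_{c+1}$ lies in $E\times A$.

Put $b=b_{m,l}(\,\cdot\,,t)$ and suppose that $b|_Z\ne0$. Assume that $b$ vanishes at a point $q\in Z\setminus E$ near $a$. Outside $E$, the map $\sigma$ is an open immersion and $Z$ is defined by the $g_{d-1,i}$. So the fibre over $t$ of $V(g_{d-1,1},\dots,g_{d-1,c},b_{m,l})$ has codimension $c+1$ in $W$ at $\sigma(q)$.

Every component of this scheme through $(\sigma(q),t)$ then has codimension at least $c+1$, hence exactly $c+1$. So the point lies in $Y_{c+1}$, a contradiction. Therefore $b|_Z$ vanishes only on $E$, and it is a monomial in the factorial ring $\mathcal O_{Z,a}$.

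Now keep the coefficients of the $g_{d-1,i}$ fixed and vary the others. Suppose that $D^m\mathfrak a_l|_Z\ne0$, and let $u^\alpha$ be the largest monomial dividing it. For general coefficients, $b|_Z$ has order exactly $\alpha_i$ along $u_i=0$. Being a monomial, it generates $(u^\alpha)$, and so $D^m\mathfrak a_l|_Z=(u^\alpha)$.

Finally, $J|_Z=\sum_{j<d}\mu^{-1}\rho^jD^j\mathfrak a_c|_Z$ is monomial. This gives the last assertion.

## Taylor expansion

*Let $h$ be a short system at $a$. Let $\mathfrak b$ be an ideal on $W$ such that, for all $m$,*
$$D^m\mathfrak b+(h)=\mathfrak n_m+(h)$$
*with $\mathfrak n_m$ monomial. Let $\tilde a$ be a point above $a$ on a later model with scale $\rho e$, where $(h)\subset(e)$. Then the Taylor ideal $G(\mathfrak b)$ of the later model is monomial at $\tilde a$.*

With $\xi_j$ as in *"Short blowups"*, define ring endomorphisms of $\widehat{\mathcal O}_{W',a}$ by
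$$r_j(\varphi)=\sum_{i\ge0}\frac{(-h_j)^i}{i!}\,\xi_j^i\varphi,\qquad r=r_1\circ\cdots\circ r_c .$$
The map $r_j$ kills $h_j$ and fixes the other $h_l$. Since $\xi_j$ is logarithmic, $r_j$ multiplies each $u_i$ by a unit. For a function $x$ on $W$ we have $\xi_j^ix\in(\rho)$ for $i\ge1$. Hence
$$r(h)=0,\qquad r(x)-x\in\rho\cdot(h),$$
and $r(D^m\mathfrak b)$ generates $\mathfrak n_m$.

Let $\alpha,\beta:\widehat{\mathcal O}_{W,\sigma(a)}\to\widehat{\mathcal O}_{\tilde a}$ be induced by $\sigma^*$ and $r\circ\sigma^*$. They are congruent modulo $\rho e$. Taylor's formula gives
$$\beta(D^m\mathfrak b)\subset\sum_{j\ge0}(\rho e)^j\,\alpha(D^{m+j}\mathfrak b),$$
and the same holds with $\alpha$ and $\beta$ exchanged. Multiply by $(\rho e)^m$ and sum over $m$. This gives
$$\sum_m(\rho e)^mD^m\mathfrak b=\sum_m(\rho e)^m\mathfrak n_m$$
in $\widehat{\mathcal O}_{\tilde a}$, hence in $\mathcal O_{\tilde a}$.

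## Decrease of order

No center meets the inverse image of $W\setminus\operatorname{Sing}X$. Indeed, there $\rho=1$, the ideal $\mathfrak a_c$ defines the regular scheme $X_c$, and $\mathfrak a_l=1$ along $X_c$ for $l<c$. So $G_1(\mathfrak a_c)=1$ and $J^*=1$ in all rounds. In the situation of (III) the centers lie over $V(I)$ for the same reason.

*We show by induction that the following hold at the beginning of round $(c,d)$.*

(i) We have a scaled model, obtained by short and combinatorial blowups.

(ii) $G(\mathfrak a_l)$ is monomial for $l\le c$, and $G(\mathfrak a_c)=G_d(\mathfrak a_c)$.

(iii) $\mathfrak a_{c+1}$ is invertible and monomial outside $X'_{c+1}$.

(iv) For $l>c$, the scheme $X_l'$ is locally defined by a short system. Near it, the ideals $\mathfrak a_i$ with $i<l$ are invertible, monomial and equal to $G(\mathfrak a_i)$.

This is clear for round $(N,B)$, where all $G(\mathfrak a_l)$ and $\mathfrak a_{N+1}$ are $1$.

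By (iv), round $(c,d)$ does not touch a neighborhood of the $X_l'$, $l>c$. Part (A) is combinatorial by *"Short blowups"* (c). It pulls back the Taylor ideals, so it preserves (i) to (iv). After it, *"Centers"* applies at every point of $V(J)$.

**The case $d>1$.** Part (B) consists of short blowups, and the $G(\mathfrak a_l)$, $l\le c$, remain monomial by *"Taylor expansion"*. On the new model write $J=(e)$. The new Taylor ideal of index $d-1$ satisfies
$$\sum_{j<d}(\rho e)^jD^j\mathfrak a_c\ \supset\ e^{d-1}\sum_{j<d}\rho^jD^j\mathfrak a_c\ =\ (e^d\mu).$$
For $j\ge d$ we have $(\rho e)^jD^j\mathfrak a_c\subset(e^d\mu)$. So $G(\mathfrak a_c)=G_{d-1}(\mathfrak a_c)$ on the new model, as required for round $(c,d-1)$.

**The case $d=1$.** Here $\mathfrak a_c=\mu J$. No component of $X_c'$ lies in $E$, so $X_c'\subset V(J)$. At a point of $X_c'$, take $h$ and $Z$ from *"Centers"*. Then $X_c'\subset V(J)\subset Z$, and $X_c'$ has the same dimension as the regular scheme $Z$. So $X_c'=Z$ and $J=(h)$ locally. In particular $X_c'$ is open and closed in $V(J)$, and $J^*$ is well defined.

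For $l<c$, the ideal $\mathfrak a_l$ does not vanish at the generic points of $X_c$. So $\mathfrak a_l|_Z$ is generated by a monomial $\kappa_l$. Near $X_c'$ we get $J^*=(h,\kappa)$ with $\kappa=\kappa_1\cdots\kappa_{c-1}$. Again (B) consists of short blowups and preserves the monomiality of the Taylor ideals.

On the new model write $J^*=(e)$. By *"Short blowups"* (c), $J$ is now the product of $e$ with the ideal of the new strict transform $X_c'$. Thus $\mathfrak a_c=(\mu e)$ outside $X_c'$. This is (iii) for round $(c-1,B)$.

At a point of the new $X_c'$, with maximal ideal $\mathfrak m$, the short system $h/e$ defines $X_c'$. So $(h)\subset e\mathfrak m$, and Nakayama's lemma gives $(e)=(\kappa)$. For $l<c$ we therefore have
$$\mathfrak a_l+(h)=(\kappa_l),\qquad (h)\subset\kappa_l\mathfrak m.$$
Hence $\mathfrak a_l=(\kappa_l)$. Moreover $G(\mathfrak a_l)\subset\mathfrak a_l+(\rho e)=(\kappa_l)$. This is (iv) for round $(c-1,B)$, and the induction is complete.

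After the last round, (iv) holds for all $l\ge1$. The $X_l'$ are pairwise disjoint, since for $i<l$ the ideal $\mathfrak a_i$ vanishes on $X_i'$ and is a monomial near $X_l'$. So *$X'$ is locally defined by short systems*. In the situation of (III), $I=\mathfrak a_1$ has become invertible and monomial.

## The diagonal

Let $\mathfrak d$ be the ideal of the diagonal$^{\langle4\rangle}$ of $W\times W$. Let $(W',E,\rho)$ be obtained from $(W,\emptyset,1)$ by short and combinatorial blowups. The subscripts $(1)$ and $(2)$ denote pull-back from the two factors of $W'\times W'$.

Logarithmic fields of the second factor lift to logarithmic fields on any sequence of combinatorial blowups $T\to W'\times W'$. Call functions $z_1,\dots,z_r$ vanishing at $p\in T$ *free* if these fields, applied to the $z_i$, give a matrix of rank $r$ at $p$. Free functions together with the boundary equations are part of a regular system of parameters.

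*We show that $T$ can be chosen such that, at each point $p$, the ideal $\mathfrak d$ has the form $(*)$ with free $z_i$, and one of the following holds.*

*(S) $\nu$ is a monomial dividing $\rho_{(1)}$ and $\rho_{(2)}$.*

*(D) $\nu=0$, $r=N$, and $\nu_N$ divides $\rho_{(2)}$.*

On $W\times W$ this is true, with (D) on the diagonal and (S) elsewhere.

In case (S) we discard the generators with $(\nu_i)=(\nu)$. In case (D), the scheme $V(z)$ is regular, transversal to the boundary, and equal to the diagonal outside the boundary. So it is the strict transform of the diagonal. Then $p$ lies over a point $(a,a)$, and $f_{(2)}-f_{(1)}\in(z)$ for all $f\in\mathcal O_{W',a}$. If $f$ is a monomial, the monomials $f_{(1)}$ and $f_{(2)}$ agree on $V(z)$, so they differ by a unit.

**Adapted generators.** Assume the assertion for $W'$. Let $h$ be a short system of length $c$ at the second projection of $p$. Let $\theta_i$, $\xi_j$ be as in *"Short blowups"* (a), acting on the second factor.

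The fields $\xi_j$ send the generators $x_{(2)}-x_{(1)}$ of $\mathfrak d$ into $(\rho_{(2)})$. So $\xi_j\mathfrak d\subset\mathfrak d+(\rho_{(2)})$. Applied to $\nu_iz_i$ this gives
$$\nu_i\,\xi_jz_i\in(z_1,\dots,z_r,\ \nu,\ \rho_{(2)}).$$
Monomials are nonzero in the domain $\mathcal O_{T,p}/(z)$. Hence
$$(\xi_jz_i)(p)=0\quad\text{whenever $\nu_i$ properly divides $\nu$ and $\rho_{(2)}$.} \tag{4}$$
In case (S) this applies to all $i$. We then put $s=r$.

In case (D), let $z_1,\dots,z_k$ be the functions to which (4) applies. Then
$$\mathfrak d=(\nu_1z_1,\dots,\nu_kz_k)+\rho_{(2)}\cdot(z).$$
The functions $\eta_j=h_{j(2)}-h_{j(1)}$ lie in $(z)$ and satisfy $\xi_j\eta_l=\delta_{jl}$. So $z_1,\dots,z_k,\eta_1,\dots,\eta_c$ are free. Complete them to generators of $(z)$ by new functions $z_{k+1},\dots,z_s$, where $s=N-c$. Subtracting constant multiples of the $\eta_j$, we may assume that $(\xi_jz_i)(p)=0$ for all $i\le s$. Then
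$$\mathfrak d=(\nu_1z_1,\dots,\nu_sz_s)+\rho_{(2)}\cdot(\eta_1,\dots,\eta_c). \tag{5}$$

In both cases the $\xi_j$ kill $z_1,\dots,z_s$ at $p$. Therefore
$$\text{the matrix }\big(\lambda_i\theta_i\,z_l\big)_{i\le N-c,\ l\le s}\text{ has rank $s$ at $p$.} \tag{6}$$

**Induction step.** Let $\widetilde W\to W'$ be the next blowup, with exceptional ideal $e$. The centers of $T\to W'\times W'$ are defined by monomial ideals. Principalizing their pull-backs one after the other by (R), we obtain combinatorial blowups $\widetilde T\to\widetilde W\times\widetilde W$ with a morphism $\widetilde T\to T$. We also principalize $(e_{(1)},e_{(2)})$. Let $\tilde p\in\widetilde T$ lie over $p$.

Suppose that the blowup is combinatorial, or that the second projection of $p$ is not in its center. Then the logarithmic fields and the scale of the second factor are pulled back, and the presentation of $\mathfrak d$ at $p$ serves at $\tilde p$.

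Otherwise the center is defined, at the second projection of $p$, by a short system $h$ and some of the $u_i$. By (3) and (6), the functions $z_1,\dots,z_s$ are free at $\tilde p$. So case (S) persists.

In case (D), let $f$ be a monomial generating $(e_{(1)},e_{(2)})$ at $\tilde p$. We have $(\eta)\subset(f)$. If equality holds, (5) is of type (S) with $\nu=\rho_{(2)}f$.

If not, then $(\eta)\subset f\mathfrak m_{\tilde p}$. The two pull-backs of the ideal of the center agree modulo $(\eta)$, because $u_{i(1)}$ and $u_{i(2)}$ differ by units. Nakayama's lemma gives $(e_{(1)})=(e_{(2)})=(f)$. The functions $\eta_l/e_{(2)}$ vanish at $\tilde p$. At this point the logarithmic fields $e\xi_j$ take the values $\delta_{jl}$ on them and the value $0$ on the $z_i$. So the $N$ functions $z_i$, $\eta_l/e_{(2)}$ are free, and (5) is of type (D) for the scale $\rho e$. This completes the induction.

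**Restriction to $X'$.** Let $X'\subset W'$ be locally defined by short systems. Then $X'\times X'$ is transversal to the boundary. Its inverse image $T_X\subset T$ is therefore obtained from it by combinatorial blowups.

At $p\in T_X$, take generators of $\mathfrak d$ adapted to the equations $h$ of $X'$. In case (D) the $\eta_j$ vanish on $T_X$. The fields $\lambda_i\theta_i$, $i\le N-c$, kill $h$ and restrict to logarithmic fields of $X'$. By (6), the restrictions of $z_1,\dots,z_s$ are free on $T_X$. So $\mathfrak d|_{T_X}$ has the form $(*)$ with free $z_i$.

## Resolution of schemes

First let $N=\dim W$. *Explicitness* and *embeddedness* were proved in *"Decrease of order"*, and *monomiality* in *"The diagonal"*.

The polar ideals, the Taylor ideals and (R) commute with smooth morphisms and field extensions. Increasing $B$ adds only empty blowups, since (A) is empty when $G$ is invertible and (B) is empty when $G=G_{d-1}$. The rounds with $\mathfrak a_c=1$ are empty too. So $\varepsilon$ commutes with smooth morphisms and field extensions. The same arguments prove (III).

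Next let $X\subset V$, where $V$ is closed in two regular schemes $U_1,U_2$ of dimension $N$. *The resolutions of $X$ in $U_1$ and in $U_2$ induce the same blowups of $V$.*$^{\langle5\rangle}$

To see this, embed $V$ diagonally in $U_1\times U_2$. At a point of $V$, choose an $N$-dimensional subspace of the tangent space which contains the tangent space of $V$ and projects isomorphically to both factors. It is the tangent space of a regular subscheme $U_3\supset V$, cut out locally by $N$ equations of $V$. After shrinking, both maps $U_3\to U_i$ are étale and the inverse image of $V$ is $V$. Then the inverse image of $X$ is $X$. Apply smooth equivariance to a disjoint union of such $U_3$ covering $V$.

Now let $N>\dim W$. Resolve $X\times\{0\}$ in $W\times\mathbb A^{N-\dim W}$, and define $\varepsilon$ by restriction to the strict transforms of $W\times\{0\}$. The scaling action of $\mathbb G_m$ on the second factor preserves all centers and all exceptional components. Each strict transform of $W\times\{0\}$ is a union of components of the fixed locus.

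At a point of this strict transform, choose a regular system of parameters consisting of eigenfunctions, in which the center and the exceptional components are coordinate subspaces. The strict transform is defined by the parameters of nonzero weight. It does not lie in the exceptional divisor, so the $u_i$ have weight zero. Hence the induced centers are regular and have normal crossings with the induced exceptional divisor. This gives *explicitness*. *Embeddedness*, *monomiality* and equivariance for smooth morphisms and field extensions are inherited.

The comparison above with $V=X$ proves *excision*. With $V=W$ it proves *equivariance* for embeddings. It also shows that the local resolutions glue if $X$ has no global embedding, for any $N$ which bounds its local embedding dimensions.

To prove (I), take combinatorial blowups of $(X')^m$ which map to $T_X$ over each projection to the factors $1$ and $j$, for $2\le j\le m$. The ideal of the fibre power is the sum of the $m-1$ pulled back ideals $(*)$. Fields of the $j$-th factor kill the functions $z_i$ belonging to the other indices. By freeness, all these functions together with the boundary equations are part of a regular system of parameters.

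To prove (II), let $h$ be a short system defining $X'$ and put $n=N-c$. The fields $\lambda_1\theta_1,\dots,\lambda_n\theta_n$ of *"Short blowups"* (a) restrict to a basis of $T_{X'}(-\log E)$, and the $\theta_i$ are a basis of $\sigma^*T_W$. In these bases the logarithmic Jacobian matrix of $X'\to W$ is diagonal with entries $\lambda_1\mid\cdots\mid\lambda_n$. Its minors of size $k$ generate $(\lambda_1\cdots\lambda_k)$. Finally, $E\cap X'$ is the inverse image of $\operatorname{Sing}X$, because the centers lie over $\operatorname{Sing}X$ and $X'\setminus E\to X$ is an open immersion.

## Analytic spaces

*For $N=\dim W$, the construction and its proofs apply to a reduced nowhere dense analytic subspace of a complex manifold $W$, over every relatively compact open subset.*

Statement (R) holds in this setting by [BM, W2]. Integral closures are coherent and are detected by arcs [LT]. The content is the coherent ideal generated by the restrictions to slices. "General" now means outside a set of measure zero.

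Only the Chow equations need a new definition. Near a point of $Y\subset U\subset\mathbb C^m$, with $U$ open, choose a linear map to $\mathbb C^n$ which presents $Y$ as a finite branched covering. For $\pi=(\pi_0,\pi')$ with $\pi'$ close to this map, put
$$P_\pi(x)=\prod_q\big(\pi_0(x)-\pi_0(q)\big).$$
The product runs, with multiplicities, over the points $q$ of this covering with $\pi'(q)=\pi'(x)$.

This function is holomorphic in $(x,\pi)$ and is the pull-back of an equation of $\pi_*[Y]$. The proof of (2) applies at every nearby point, so the local Chow ideals glue. The proof of *"Rank"* uses only a general $\pi$ in a nonempty open set. The remaining sections apply without change.

## Appendix

The following notes record where the ingredients come from.

⟨1⟩ Lowering the order by means of derivative ideals is the method of Hironaka [H], Giraud [G] and Villamayor [V]. The alternation of monomial and non-monomial steps appears in [EH] and, in logarithmic form, in [ATW1]. Along an arc, $G(\mathfrak b)$ is the Gauss norm of $\mathfrak b$ on a ball of radius $|\rho|$.

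⟨2⟩ Ideals of Chow equations go back to Cayley. Their integral closures were studied by Kollár [K1, §4]. The facts on multiplicities and reductions used for (2) are in [HS].

⟨3⟩ Preparing a locus of lower dimension first is Jung's strategy [Ju]. Polar varieties are used in equisingularity theory by Teissier [Te]. The picture of boxes around a chain of subvarieties was suggested by Mostowski's Lipschitz stratifications [Mo] and Halupczok's t-stratifications [Hal].

⟨4⟩ The ideal of the diagonal was brought into Lipschitz geometry by Pham and Teissier [PT]. Logarithmic Fitting ideals and their behavior under blowup are studied in [PS] and [BBGM].

⟨5⟩ The comparison of two embeddings by étale maps is standard, see [W1] and [K2].
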